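\documentclass{amsart}
\usepackage{amssymb}

\title[Local cohomology for regular ring spectra]
  {The local cohomology theorem \\ for regular ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
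\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tmf}{tm\!f}
\newcommand{\longto}{\longrightarrow}

\begin{document}

\begin{abstract}
We prove that a connective commutative local ring spectrum of finite
fp-type, whose residue field is a small module, has Noetherian homotopy,
satisfies a local cohomology theorem, and satisfies the telescope
conjecture.  This extends the local cohomology theorem for topological
modular forms to all heights and primes, and removes the need to know
the homotopy ring.  Without the smallness hypothesis, we characterise
the Noetherian property in terms of the telescopic localisations.
\end{abstract}

\maketitle

\section{Introduction}

A local cohomology theorem for a commutative ring spectrum~$R$ identifies
the derived torsion of~$R$ at an ideal of $\pi_*(R)$ with a suspension of
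its Brown--Comenetz or Anderson dual.  Bruner, Greenlees and
Rognes~\cite{BGR21} prove such theorems for the $p$-completions of $ko$
and $\tmf$, and work out the associated spectral sequences.  For $\tmf$
at $p=2$ their equivalences are
\begin{equation} \label{eq:tmf}
\Gamma_{(2,B,M)} \tmf \simeq C^f_2 \tmf \simeq \Sigma^{-23} I(\tmf) \,,
\qquad
\Gamma_{(B,M)} \tmf \simeq \Sigma^{-22} I_{\bZ_2}(\tmf) \,.
\end{equation}
The proofs draw on the calculation of $\pi_*(\tmf)$, which supplies the
classes $B$ and~$M$ and shows that $\pi_*(\tmf)$ is finite over
$\bZ_2[B,M]$.  The purpose of this paper is to show that the existence
of such classes, and with it the whole of~\eqref{eq:tmf}, is a general
property of regular ring spectra, valid at every height.

We fix a prime~$p$.  Let $R$ be a connective commutative $S$-algebra
with $\pi_0(R) = \bZ_p$ and each $\pi_t(R)$ finitely generated
over~$\bZ_p$.  (In the body of the paper $\pi_0(R)$ may be any complete
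Noetherian local ring with perfect residue field of characteristic~$p$.)
We say that $R$ has \emph{fp-type at most~$n$} if $R \wedge V$ is
bounded above for a finite spectrum~$V$ of type~$n+1$.  We say that $R$
is \emph{regular} if $\bF_p$ is a small $R$-module, or equivalently if
$\pi_*(\bF_p \wedge_R \bF_p)$ is finite, and we then write $a$ for the
top degree of this graded group.  For $\tmf$ at $p=2$ both conditions,
and the value $a=23$, can be read off from
$H^*(\tmf) \cong \cA/\!/\cA(2)$.

Our main result, Theorem~\ref{thm:main} with
Corollary~\ref{cor:anderson}, says that these two conditions suffice.
If $R$ is regular of fp-type at most~$n$, then there are classes
$x_1, \dots, x_n \in \pi_*(R)$, with $x_i$ a $v_i$-element, such that
$\pi_*(R)$ is a finitely generated $\bZ_p[x_1,\dots,x_n]$-module, and
there are equivalences of $R$-modules
\begin{gather}
\Gamma_{(p,x_1,\dots,x_n)} R \simeq C^f_n R \simeq C_n R
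  \simeq \Sigma^{-a} IR \,, \label{eq:main} \\
\Gamma_{(x_1,\dots,x_n)} R \simeq \Sigma^{1-a} I_{\bZ_p} R \,.
\end{gather}
Here $C^f_n R$ and $C_n R$ are the fibres of $R \to L^f_n R$ and
$R \to L_n R$.  In particular there is a local cohomology spectral
sequence
$$
E_2^{s,t} = H^s_{(p,x_1,\dots,x_n)}(\pi_*(R))_t
  \Longrightarrow_s \pi_{t-s}(\Sigma^{-a} IR) \,,
$$
concentrated in filtrations $0 \le s \le n+1$.  When $R$ is not assumed
to be regular, Theorem~\ref{thm:criterion} shows that a local cohomology
theorem can only hold if $\pi_*(R)$ is Noetherian, and that this happens
precisely when each telescopic localisation $L_{T(h)} R$, for
$1 \le h \le n$, contains $v_i$-elements for all $1 \le i \le h$.  The
image-of-$J$ spectrum shows that regularity cannot simply be omitted.

Duality statements that do not mention $\pi_*(R)$ were already known in
wide generality.  Mahowald and Rezk~\cite{MR99} describe the dual of
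$C^f_n R$, and Dwyer, Greenlees and Iyengar~\cite{DGI06} describe the
$\bF_p$-cellularisation of a Gorenstein ring spectrum.  Greenlees and
Stojanoska~\cite{GS18} compare the two, and relate them to Anderson
self-duality, which Meier~\cite{Mei18} studies in the presence of level
structures.  To pass from these colocalisations to local cohomology one
needs a suitable ideal in $\pi_*(R)$.  The descent lemma
\cite[Lem.~5.17]{BGR21} takes such an ideal as given, together with a map
to a simpler ring spectrum, while Barthel, Heard and
Valenzuela~\cite{BHV18} assume that $\pi_*(R)$ is Noetherian.  What is
new here is the construction of the ideal.  It is a chromatic counterpart
of the finite generation theorems of Dwyer--Wilkerson~\cite{DW94} for
finite loop spaces and Friedlander--Suslin~\cite{FS97} for finite group
schemes.

The middle equivalence in~\eqref{eq:main} is the telescope conjecture
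for~$R$.  Although false for general spectra~\cite{BHLS23}, it was
conjectured in~\cite{MR99} for all fp-spectra.  It has been verified for
connective higher real $K$-theories by Carrick and Hill~\cite{CH25}, and
for the algebraic $K$-theory of truncated Brown--Peterson spectra by
Angelini-Knoll~\cite{AK26}.  We obtain it for all regular commutative
ones.

The proof descends through a sequence of Moore ring spectra $V_j$.
Section~\ref{sec:periodic} reduces each step to showing that a Bockstein
spectral sequence collapses at a finite stage.  In
Section~\ref{sec:closed} we show that the points where it fails to do so
form a projective variety, and that at a point of maximal height in that
variety the completion of~$R$ lacks some $v_i$-element.  In
Section~\ref{sec:geometric} we show that for regular~$R$ each such
completion is, after extension of the residue field, an algebra over the
fixed points of a Lubin--Tate spectrum for a finite group, and therefore
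lacks none.  The main tools there are the Nullstellensatz of Burklund,
Schlank and Yuan~\cite{BSY22} and the idempotents of Jeff Smith.  The
conclusions are drawn in Section~\ref{sec:theorems}.  We do not know
whether the hypothesis of finite fp-type can be removed;
see Remark~\ref{rem:open}.

\section{Regular ring spectra}

\subsection{Local ring spectra}

All spectra are $p$-local, all ideals are homogeneous, and $q$ always
denotes a power of~$p$.  Commutative $S$-algebras are the same as
$E_\infty$-rings.  A module \emph{builds} the objects of the localising
subcategory that it generates, and \emph{finitely builds} those of the
thick subcategory.  The \emph{small} $R$-modules are those finitely
built by~$R$, and we write $D = F_R(-,R)$.  For a finite sequence~$J$ of
homotopy classes, $M/J$ denotes the iterated cofibre and $\Gamma_J M$
the stable Koszul complex.  We recall from~\cite[\S2]{BGR21} that
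$\Gamma_J \simeq \Cell_{R/J}$, that $C^f_n \simeq \Cell_{R \wedge V}$ for
$V$ of type~$n+1$, and that modules which build one another define the
same cellularisation.

\begin{definition}
A connective commutative $S$-algebra~$R$ is \emph{local} if
$\Lambda = \pi_0(R)$ is a complete Noetherian local ring, with maximal
ideal~$\fm$ and perfect residue field~$k$ of characteristic~$p$, and each
$\pi_t(R)$ is finitely generated over~$\Lambda$.  We write $\fn$ for the
kernel of $\pi_*(R) \to k$.  A local~$R$ is \emph{regular} if $k$ is a
small $R$-module.  It has \emph{fp-type at most~$n$}, where $n \ge 0$, if
$R \wedge V$ is bounded above for one, hence every, finite spectrum~$V$
of type~$n+1$.
\end{definition}

From now on $R$ is local.  An $R$-module~$M$ is of \emph{finite type} if
it is bounded below and each $\pi_t(M)$ is finitely generated
over~$\Lambda$.  It then has a minimal CW structure, with cells indexed
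by a basis of $\pi_*(k \wedge_R M)$.  We say that $M$ has \emph{finite
length} if the $\Lambda$-module $\bigoplus_t \pi_t(M)$ has finite length.
These are the modules finitely built by~$k$.

\begin{lemma} \label{lem:small}
Let $R$ be regular and let $M$ be of finite type.  If $M \wedge V$ has
finite length for some nontrivial finite spectrum~$V$, then $M$ is a
finite CW $R$-module.
\end{lemma}

\begin{proof}
The module $M \wedge V$ is finitely built by~$k$, hence small.  Therefore
$\pi_*(k \wedge_R M) \otimes H_*(V;\bF_p)$ is finite-dimensional over~$k$.
\end{proof}

\subsection{Extension of the residue field}

Let $S_k$ denote the spherical Witt vectors of~$k$,
cf.~\cite[Ex.~5.2.7]{Lur18}.  By their universal property $R$ is an
$S_k$-algebra.  For a perfect extension field $k'$ of~$k$, let $R_{k'}$
be the $\fm$-completion of $R \wedge_{S_k} S_{k'}$.  Then
$\Lambda' = \pi_0(R_{k'})$ is a complete Noetherian local ring,
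faithfully flat over~$\Lambda$, with $\Lambda'/\fm\Lambda' = k'$, and
$$
\pi_*(R_{k'} \wedge_R M) \cong \Lambda' \otimes_\Lambda \pi_*(M)
$$
for all $R$-modules~$M$.  Thus $R_{k'}$ is local, and it inherits
regularity and any bound on the fp-type from~$R$.  We refer to the
replacement of $R$ by $R_{k'}$ as \emph{extending~$k$}.

\subsection{Gorenstein duality}

Let $IR$ be the $R$-module that represents
$M \mapsto \Hom_\Lambda(\pi_0(M), \mathcal{I})$, where $\mathcal{I}$ is
the injective hull of~$k$.  For $\Lambda = \bZ_p$ this is the
Brown--Comenetz dual of~$R$.  Its homotopy is bounded above and
$\fm$-power torsion, so $k$ builds~$IR$.  The following result is
essentially contained in~\cite[\S8]{DGI06}; we include a proof to
identify the shift.

\begin{proposition} \label{prop:gorenstein}
Let $R$ be regular, and let $a$ be the top degree of
$\pi_*(k \wedge_R k)$.  Then $\Cell_k R \simeq \Sigma^{-a} IR$.
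\end{proposition}

\begin{proof}
The $k$-module $Dk$ is a sum of suspensions of~$k$, and
$k \wedge_R Dk \simeq F_R(k,k)$ is the $k$-linear dual of
$k \wedge_R k$.  Comparing dimensions and degrees gives
$Dk \simeq \Sigma^{-a} k$.

Let $N$ be the fibre of $R \to k$, and let $N_s$ be the cofibre of
$N^{\wedge s} \to R$, with smash powers formed over~$R$.  Since
$k \wedge_R N \to k$ is null, $\hocolim_s DN_s \to R$ becomes an
equivalence after applying $F_R(k,-)$.  The cofibre of
$DN_s \to DN_{s+1}$ is $D(k \wedge_R N^{\wedge s})$, a finite sum of
modules $\Sigma^{-a-i} k$ with $i \ge 0$.  Hence the colimit is
$\Cell_k R$, and $Dk = DN_1 \to \Cell_k R$ is injective on $\pi_{-a}$.
We can therefore choose a map $\Cell_k R \to \Sigma^{-a} IR$ that is
nonzero on~$Dk$.  After applying $\pi_* F_R(k,-)$ it is a nonzero map of
one-dimensional vector spaces.  Since $k$ builds both modules, it is an
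equivalence.
\end{proof}

\section{Periodic elements} \label{sec:periodic}

\subsection{$v_i$-elements}

We use the nilpotence theorem~\cite{DHS88}, \cite[Thm.~3]{HS98} in the
following form.  A homotopy class of a ring spectrum is nilpotent if its
Hurewicz image in $BP$-homology is nilpotent, or if its Hurewicz image in
$K(m)$-homology is nilpotent for each $0 \le m \le \infty$.  The next
notion is taken from Hovey~\cite{Hov97}.

\begin{definition}
Let $A$ be a homotopy commutative ring spectrum and let $i \ge 1$.  A
class in $\pi_*(A)$ of positive even degree is a \emph{$v_i$-element} if
it is a unit in $K(i)_*(A)$ and is nilpotent in $K(m)_*(A)$ for
$i < m \le \infty$.  A \emph{periodic sequence of length~$h$} is a
sequence $x_1, \dots, x_h$ in which each $x_i$ is a $v_i$-element.
\end{definition}

The property of being a $v_i$-element is preserved by ring maps and by
taking powers.  If $K(i)_*(A) = 0$, then zero is a $v_i$-element.

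\begin{lemma} \label{lem:radical}
Let $A$ be an $E_3$-ring with $\pi_*(A)$ Noetherian and $p$ nilpotent.
Any two periodic sequences $x_1, \dots, x_h$ and $y_1, \dots, y_h$ of the
same length generate ideals with the same radical.
\end{lemma}

\begin{proof}
The module $N = A/(x_1,\dots,x_h)$ is $K(m)$-acyclic for $m \le h$, hence
so is the ring spectrum $F_A(N,N)$.  By the nilpotence theorem each $y_i$
acts nilpotently on~$N$.  If a prime ideal contains all the~$x_i$, then
the localisation of $\pi_*(N)$ at that prime is nonzero by Nakayama's
lemma, so the prime contains all the~$y_i$.  The converse holds by
symmetry.
\end{proof}

\subsection{Moore ring spectra}

From now on $R$ has fp-type at most~$n$.  We fix maps of $E_3$-rings
$$
S = V_0 \longto V_1 \longto \dots \longto V_{n+1}
$$
with $V_{j+1} \simeq V_j/w_j$ as $V_j$-modules, where
$w_j \in \pi_*(V_j)$ has Hurewicz image $v_j^{a_j}$ in
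$BP_*(V_j) = BP_*/(v_0^{a_0}, \dots, v_{j-1}^{a_{j-1}})$, with $v_0 = p$
and $a_j \ge 1$.  The classes~$w_j$ come from the periodicity
theorem~\cite{HS98}, cf.~\cite[\S4]{HSt99}.  The ring structures come from
Burklund's theorem~\cite[Thm.~1.4]{Bur22}: if $v$ is the square of a
class of even degree in an $E_{m+1}$-ring~$V$, with $m \ge 2$, then
$V/v^{m+1}$ is an $E_m$-$V$-algebra.  For $j \ge 1$ the class $w_j$ is a
$v_j$-element, and we put $T(j) = V_j[1/w_j]$.

Let $A = R \wedge V_j$.  We call a class $y \in \pi_*(A)$ of even degree
\emph{central} if $y \wedge 1 = 1 \wedge y$ in $\pi_*(A \wedge_R A)$.
The central classes form a $\Lambda$-subalgebra.  If $y$ is central and
$M$ and~$N$ are $A$-modules, then the two actions of~$y$ on
$M \wedge_R N$ agree, and every $R$-module map $M \to N$ commutes
with~$y$.

\begin{lemma} \label{lem:central}
If $y \in \pi_*(A)$ has even degree, then $y^q$ is central for large~$q$.
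\end{lemma}

\begin{proof}
We may assume $j \ge 1$.  Put $H_i = BP_*(V_j \wedge V_i)$ for
$0 \le i \le j$.  For $i<j$ the image of $w_i$ in $H_i$ is
$v_i^{a_i} \cdot 1 = 0$, so $H_{i+1}$ is free over $H_i$ on $1$ and a
class $\epsilon_i$ of odd degree.  The multiplication $H_j \to H_0$ kills
all classes of odd degree, since $H_0$ is even, so its kernel on $H_i$ is
the ideal $(\epsilon_0, \dots, \epsilon_{i-1})$.  If we write
$\epsilon_i^2 = b + b'\epsilon_i$ with $b, b' \in H_i$, then $b$ and~$b'$
lie in this kernel.  By induction each $\epsilon_i$ is nilpotent.

In the same way, the square-free monomials in the $\epsilon_i$ form a
basis for $BP_*(A \wedge_R A)$ over $BP_*(A)$.  The kernel of the
multiplication $BP_*(A \wedge_R A) \to BP_*(A)$ is therefore nilpotent,
and $y \wedge 1 - 1 \wedge y$ is nilpotent by the nilpotence theorem.
Since $p$ is also nilpotent, the claim follows from the binomial theorem.
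\end{proof}

\subsection{The Bockstein filtration}

Let $1 \le j \le n+1$, and put $A' = R \wedge V_{j-1}$ and $w = w_{j-1}$,
so that $A = A'/w$.  Let $B_r \subset \pi_*(A)$ be the image of the
classes in $\pi_*(A')$ that are killed by~$w^r$.  Equivalently, $B_r$ is
the image in homotopy of the composite
$$
\beta_r \colon \Sigma^{-1-r|w|} A'/w^r \longto A' \longto A \,.
$$
We obtain an ascending chain $B_1 \subset B_2 \subset \dots$ of
$\pi_*(R)$-submodules of $\pi_*(A)$.  The argument for the next lemma is
adapted from~\cite[\S3]{HS98}.

\begin{lemma} \label{lem:operators}
Let $y_1, \dots, y_l \in \pi_*(A)$ be central, and suppose given finitely
many graded $R$-module maps between the modules $A'/w^s$ with
$1 \le s \le r$.  For large~$q$ there are homotopy commuting self-maps
$y_1^q, \dots, y_l^q$ of each of these $R$-modules, given by
multiplication for $s=1$, that commute with the given maps.
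\end{lemma}

\begin{proof}
Let $y$ and $y'$ be self-maps, of the same even degree, of two of these
modules $M$ and~$M'$.  Put $\ad(g) = y'g - gy$ for
$g \in \pi_* F_R(M,M')$.  This graded group is killed by a power of~$p$,
so by the binomial theorem some power of $\ad$ kills~$g$ if and only if
$(y')^q g = g y^q$ for large~$q$.  Call the pair $(y,y')$
\emph{compatible} if this holds for all~$g$.  A central class is
compatible with itself.

Suppose that self-maps of $A'/w^s$ have been chosen for $s<r$, with all
ordered pairs compatible.  The module $A'/w^r$ is the cofibre of a graded
map from $A'/w^{r-1}$ to~$A$.  After passing to $q$-th powers the
self-maps commute with this map, so they induce a self-map of $A'/w^r$.
Local nilpotence of $\ad$ passes to the middle term of an exact sequence.
Hence the new self-map is compatible with the earlier ones, in both
orders, and then also with itself.  Carry this out for each~$y_i$.
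Finally, apply compatibility with $g$ running through the given maps and
the self-maps just constructed.
\end{proof}

\begin{definition}
For $0 \le j \le n+1$, we say that $R$ satisfies $(F_j)$ if
$\pi_*(R \wedge V_j)$ is a finitely generated
$\Lambda[y_1,\dots,y_n]$-module, for some periodic sequence
$y_1, \dots, y_n$ in $\pi_*(R \wedge V_j)$.
\end{definition}

Condition $(F_{n+1})$ holds by hypothesis, with all $y_i = 0$.  Our aim
is to prove~$(F_0)$.

\begin{lemma} \label{lem:step}
If $(F_j)$ holds and the chain $(B_r)$ is eventually constant, then
$(F_{j-1})$ holds.
\end{lemma}

\begin{proof}
Suppose that $B_s = B_r$ for $s \ge r$, and let $\Theta$ be the $w$-power
torsion in $\pi_*(A')$.  Each class in~$\Theta$ is the sum of a class
killed by $w^r$ and a class in $w\Theta$.  Thus
$w^r \Theta = w^{r+1} \Theta$, which is zero by Nakayama's lemma.

The $y_i$ with $i<j$ are nilpotent and may be discarded.  Let $i \ge j$.
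By Lemmas~\ref{lem:central} and~\ref{lem:operators}, applied to the
projection $A'/w^{r+1} \to A$, some power $y_i^q$ lifts to
$\pi_*(A'/w^{r+1})$.  The boundary of $y_i^q$ in $\pi_*(A')$ is $w^r$
times the boundary of the lift, so it lies in $w^r\Theta = 0$.  Hence
$y_i^q$ lifts to a class $y'_i \in \pi_*(A')$.  For $m \ge j$ the ring
$K(m)_*(A)$ is free of rank two over $K(m)_*(A')$, so $y'_i$ is a
$v_i$-element.  Put $y'_{j-1} = w$ if $j \ge 2$, and $y'_i = 0$ for
$i<j-1$.  The submodule $\pi_*(A')/w \subset \pi_*(A)$ is finitely
generated over $\Lambda[y'_1,\dots,y'_n]$, hence so is $\pi_*(A')$, again
by Nakayama's lemma.
\end{proof}

\section{Closed points} \label{sec:closed}

In this section and the next we assume that $k$ is algebraically closed,
and that $(F_j)$ holds for a given $0 \le j \le n+1$.  As before,
$A = R \wedge V_j$.

\subsection{Completion}

Taking powers, we arrange that $y_1, \dots, y_n$ have a common
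degree~$d$, such that the $\Lambda$-algebra $\bigoplus_t \pi_{dt}(A)$ is
generated by $\pi_d(A)$.  Extend them to generators $y_1, \dots, y_l$ of
$\pi_d(A)$.  Then replace all the $y_i$ by their $q$-th powers, and $d$
by~$qd$, so as to make them central.  Consider the polynomial rings
$$
P = \Lambda[y_1,\dots,y_l] \supset P^{(q)} = \Lambda[y_1^q,\dots,y_l^q] \,.
$$
We identify the closed points of each $\Proj P^{(q)}$ with those of
$\Proj P$, which form the set $\bP^{l-1}(k)$.

Let $c = (c_1 : \dots : c_l)$ be a closed point in the support of
$\pi_*(A)$.  Its \emph{height} is the least $h$ with $c_h \ne 0$; we have
$\max(j,1) \le h \le n$.  Normalise so that $c_h = 1$, and let
$\fq \subset P$ be generated by $\fm$ and the classes $y_i - [c_i] y_h$
for $i \ne h$, where $[c_i] \in \Lambda$ is the Teichm\"uller lift.  For
a finitely generated graded $P^{(q)}$-module~$Q$, let $\widehat Q$ be
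obtained by inverting $y_h^q$ and completing each degree at the
point~$c$.  This is an exact functor, it is unchanged when $q$ is
increased, and $\widehat Q = 0$ precisely when $c$ is not in the support
of~$Q$.  The ring $\widehat{\pi_*(A)}$ is Noetherian.  Its degree zero
part is local, because the original $y_i$ define a closed immersion in
projective space and the $q$-th power map is bijective on~$\bP^{l-1}(k)$.

Using a finite list of generators for~$\fq$, put
$$
K_0 = A/\fq \,, \qquad K = K_0[1/y_h] \,, \qquad \widehat R = L_K R \,,
$$
where $L_K$ denotes Bousfield localisation of $R$-modules with respect to
$K \wedge_R (-)$.  Thus $\widehat R$ is a commutative $R$-algebra.  The
module $K_0$ is small, and $K_0/y_h$ has finite length.  The module $K$
is nonzero and periodic, and each $\pi_t(K)$ has finite length
over~$\Lambda$.

\begin{lemma} \label{lem:K}
The module $K$ is finitely built by $K \wedge V_h \simeq K \wedge T(h)$,
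it is equivalent to $L_{T(h)} K_0$, and it is $K$-local.  Every $K$-local
module is $T(h)$-local.
\end{lemma}

\begin{proof}
Since $p, y_1, \dots, y_{h-1} \in \fq$, the module $K_0$ is
$K(m)$-acyclic for $m<h$.  For these~$m$ the nilpotence theorem shows
that $w_m$ is nilpotent in $F_R(K_0,K_0) \wedge V_m$.  Hence
$K_0 \wedge V_h$ finitely builds~$K_0$.  Likewise $y_h$ is nilpotent in
$A \wedge V_{h+1}$, so $K \wedge V_{h+1} \simeq *$ and
$K \wedge V_h \simeq K \wedge T(h)$.  By centrality $K$ is a retract of
$K_0 \wedge_R A[1/y_h]$, and $K$ finitely builds the latter module, since
it is equivalent to $K \wedge V_j$.  So $K \wedge T(h)$ finitely
builds~$K$.  It follows that $K$ is $T(h)$-local, and that $T(h)$-acyclic
modules are $K$-acyclic, which gives the last claim.

The cofibre of $K_0 \to K$ is built by $K_0/y_h$, hence by~$k$, so it is
$T(h)$-acyclic.  Thus $K \simeq L_{T(h)} K_0$.  If $N$ is $K$-acyclic,
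then $N \wedge_R K_0$ and hence $N \wedge_R DK_0$ are $T(h)$-acyclic, so
$F_R(N,K) \simeq F_R(N \wedge_R DK_0, L_{T(h)} R) \simeq *$.
\end{proof}

\begin{lemma} \label{lem:completion}
For $M = A$, and for $M = A'/w^r$ if $j \ge 1$, the natural homomorphism
extends to an isomorphism
$\widehat{\pi_*(M)} \cong \pi_*(\widehat R \wedge_R M)$.
\end{lemma}

\begin{proof}
Let $\widehat A$ be the completion of the $A$-module $A[1/y_h]$ at~$\fq$.
Its homotopy is $\widehat{\pi_*(A)}$, since $P$ is Noetherian,
cf.~\cite{GM95}.  It is a limit of modules finitely built by~$K$, so it
is $K$-local.  The fibre $N$ of $A \to \widehat A$ satisfies
$N[1/y_h]/\fq \simeq *$.  On $K \wedge_R N$ the class $y_h$ acts
invertibly, and the generators of~$\fq$ act nilpotently, through the
first factor.  By centrality the same holds through the second factor,
and it follows that $K \wedge_R N \simeq *$.  Hence
$\widehat A \simeq L_K A \simeq \widehat R \wedge_R A$.

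By Lemma~\ref{lem:operators}, some $P^{(q)}$ acts on the long exact
sequences relating $A$, $A'/w^s$ and $A'/w^{s-1}$ for $s \le r$, both
before and after smashing with~$\widehat R$.  By induction, $y_h^q$ acts
invertibly on $\pi_*(\widehat R \wedge_R A'/w^s)$, and each degree of
this module is derived complete at~$c$, since these properties pass to
kernels, cokernels and extensions.  The natural homomorphisms therefore
extend uniquely over the completions, and the five lemma applies.
\end{proof}

\subsection{The locus of unbounded torsion}

Let $j \ge 1$.  By Lemma~\ref{lem:operators}, each $B_r$ is a
$P^{(q)}$-submodule of $\pi_*(A)$, for a value of~$q$ that may grow
with~$r$.  By Lemma~\ref{lem:completion}, its completion
$\widehat B_r \subset \pi_*(\widehat A)$ is the image of
$\widehat R \wedge_R \beta_r$, so it is a $\pi_*(\widehat R)$-submodule.
Let $Z \subset \bP^{l-1}(k)$ be the set of points at which the chain
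$(\widehat B_r)$ is not eventually constant.

\begin{proposition} \label{prop:locus}
\leavevmode
\begin{enumerate}
\item
The set $Z$ is Zariski closed, and its formation commutes with
algebraically closed extensions of~$k$.  If it is empty, then $(B_r)$ is
eventually constant.
\item
If $c \in Z$ has maximal height~$h$ among the points of~$Z$, then the
ring $\pi_*(\widehat R)$ formed at~$c$ contains no periodic sequence of
length~$h$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For each~$r$ choose $q$ such that $B_r$ is a $P^{(q)}$-submodule, and
let $Q(r) \subset \pi_*(A)/B_r$ be the $P^{(q)}$-submodule generated by
all the $B_s/B_r$.  Its completion at a point is generated by the
$\widehat B_s/\widehat B_r$, so it vanishes precisely when
$\widehat B_s = \widehat B_r$ for all $s \ge r$.  The supports of the
$Q(r)$ thus form a descending chain of closed sets with intersection~$Z$,
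and $Z$ is the support of $Q = Q(r)$ for any large~$r$.  The modules
$Q(r)$ are compatible with extending~$k$, by flatness.  If $Z$ is empty,
then $Q$ is finitely generated over~$\Lambda$, and its chain of
$\Lambda$-submodules $B_s/B_r$ is eventually constant.

(2) By maximality $y_1, \dots, y_h$ have no common zero on~$Z$, so $Q$ is
finitely generated over $\Lambda[y_1^q,\dots,y_h^q]$.  Consequently
\begin{equation} \label{eq:length}
\widehat Q_t \big/
  \bigl(\fm, (y_1/y_h)^{q'}, \dots, (y_{h-1}/y_h)^{q'}\bigr)
\quad\text{has finite length over $\Lambda$}
\end{equation}
for each degree~$t$ and each power $q' \ge q$ of~$p$.

Suppose that $x_1, \dots, x_h$ is a periodic sequence in
$\pi_*(\widehat R)$.  We may assume that all the $x_i$ have the same
degree~$ed$.  Apply Lemma~\ref{lem:radical} to
$\widehat A = \widehat R \wedge V_j$, with lengths $h-1$ and~$h$.  It
shows that the $x_i/y_h^e$ with $i<h$ lie in the maximal ideal of the
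local ring $\pi_0(\widehat A)$, and then that $x_h/y_h^e$ is a unit.  So
$x_h$ acts invertibly on each $\widehat R \wedge_R A'/w^s$.  Therefore
$x_h^{\pm1}$ and the classes $z_i = x_i/x_h$, for $i<h$, preserve every
$\widehat B_s$, and hence also~$\widehat Q$.

Let $O \subset \pi_0(\widehat A)$ be the subring generated by the $z_i$
and the image of the degree zero part of $\widehat{P^{(q)}}$.  It is a
complete Noetherian local ring, over which $\pi_0(\widehat A)$ and
$\widehat Q_t$ are finite.  For $i<h$ the class $(y_i/y_h)^q$ lies in the
radical of $(z_1,\dots,z_{h-1})$ in $\pi_0(\widehat A)$, by
Lemma~\ref{lem:radical}, and hence also in~$O$, by lying over.  Now
\eqref{eq:length} shows that $\widehat Q_t/(\fm,z_1,\dots,z_{h-1})$ has
finite length.  By completeness, $\widehat Q_t$ is finitely generated
over the Noetherian ring $\Lambda[[z_1,\dots,z_{h-1}]]$.  The degree~$t$
parts of the $\widehat B_s/\widehat B_r$ are closed subgroups preserved
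by $\Lambda$ and the~$z_i$, so they are submodules, and this chain is
eventually constant.  Multiplication by~$x_h$ reduces us to finitely many
values of~$t$.  Hence $c \notin Z$, a contradiction.
\end{proof}

\section{Geometric points} \label{sec:geometric}

We keep the notation of the previous section, for a fixed closed
point~$c$ of height~$h$ in the support of $\pi_*(A)$.

\subsection{Ranks and supports}

A \emph{geometric point} of a commutative $S$-algebra~$R'$ is a map
$f \colon R' \to E$ of commutative $S$-algebras, where $E = E_h(k')$ is
the Lubin--Tate spectrum of height~$h$ over an algebraically closed
field~$k'$.  Let $\kappa = E/(p,u_1,\dots,u_{h-1})$, with a homotopy
associative $E$-linear product~\cite{Str99}, so that
$\kappa_* = k'[u^{\pm1}]$ with $|u|=2$.  The functor
$\kappa_f(M) = \pi_*(\kappa \wedge_{R'} M)$ satisfies a K\"unneth formula
and vanishes on $K(h)$-acyclic modules.  We call its dimension
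over~$\kappa_*$ the \emph{rank} $\rho_f(M)$.

Let $X$ be the class of geometric points $f$ of~$R$ with $\rho_f(K) > 0$.
Since $\fm$ acts nilpotently on~$K$, each $f \in X$ induces an embedding
$k \subset k'$.  For a small $R$-module~$M$ put
$\supp M = \{ f \in X \mid \rho_f(M) > 0 \}$.

Burklund, Schlank and Yuan~\cite[Thm.~C, Thm.~5.1]{BSY22} prove that the
geometric points of a $T(h)$-local commutative $S$-algebra jointly detect
smash nilpotence of maps between compact $T(h)$-local modules.  We use
the following consequence.

\begin{lemma} \label{lem:null}
Let $M$ be a small module over a commutative $R$-algebra~$R'$.  If
$M \wedge_R K$ is nontrivial, then $\rho_f(M) > 0$ for some geometric
point $f$ of~$R'$ whose restriction to~$R$ lies in~$X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:K}, $M \wedge_R K$ is a compact and dualisable
$T(h)$-local module over $L_{T(h)} R'$.  Its smash powers are nontrivial,
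so its identity map is not smash nilpotent.  Hence
$E \wedge_{R'} M \wedge_R K$ is nontrivial for some~$f$.  This is a
$K(h)$-local $E$-module, so it remains nontrivial after applying
$\kappa \wedge_E (-)$.  Now use the K\"unneth formula.
\end{proof}

\begin{lemma} \label{lem:connected}
Let $M$, $M_1$ and $M_2$ be small $R$-modules.
\begin{enumerate}
\item
If $\supp M = X$, then $M$ builds~$K$.
\item
If $X$ is the disjoint union of $\supp M_1$ and $\supp M_2$, then one of
these is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cofibre $R[1/M]$ of $\Cell_M R \to R$ is a commutative
$R$-algebra, and the modules that it annihilates are those built by~$M$.
No member of $\supp M$ extends over $R[1/M]$, so
$R[1/M] \wedge_R K \simeq *$ by Lemma~\ref{lem:null}.

(2) Put $R_i = R[1/M_i]$.  The fibre of $R \to R_1 \times R_2$ is built by
$M_1 \wedge_R M_2$ together with $R_1 \wedge_R R_2$, and both are
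$K$-acyclic by Lemma~\ref{lem:null}.  Thus
$\widehat R \simeq L_K R_1 \times L_K R_2$.  Since
$\pi_0(\widehat R \wedge V_j)$ is local, $L_K R_i \wedge V_j \simeq *$ for
one value of~$i$.  As $K$ is a retract of $K \wedge V_j$, this gives
$R_i \wedge_R K \simeq *$.  So $M_i$ builds~$K$, and $\supp M_i = X$.
\end{proof}

\subsection{Smith's idempotents}

The following construction is due to Jeff Smith,
cf.~\cite[App.~C]{Rav92}.  Its use to turn statements about vanishing
into statements about dimensions follows Kuhn and Lloyd~\cite{KL20}.

\begin{lemma} \label{lem:smith}
For each $r \ge 1$ there is a construction $\Phi_r$ on small modules over
commutative $S$-algebras, compatible with base change, such that
$\Phi_r M$ is small, and $\rho_f(\Phi_r M) > 0$ if and only if
$\rho_f(M) \ge r$.
\end{lemma}

\begin{proof}
Let $\mu$ be the partition with parts $\mu_i = (p-1)(pr+1-i)$ for
$1 \le i \le pr$, and let $e$ be its size.  Its hook lengths are prime
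to~$p$, so its Young symmetriser is a unit multiple of an idempotent
$\varepsilon \in \bZ_{(p)}[\Sigma_e]$.  Let $W$ be a graded vector space
with even and odd dimensions both equal to~$b$.  The rank of
$\varepsilon$ on $W^{\otimes e}$, for the signed permutation action, is
the same in characteristic~$p$ as in characteristic zero.  By the hook
theorem~\cite{BR87} it is nonzero if and only if $\mu_{b+1} \le b$.  For
$b = (p-1)\rho$ this says that $\rho \ge r$.

Let $N$ be the sum of $p-1$ copies of $M \vee \Sigma M$, and let
$\Phi_r M$ be the summand of $N^{\wedge e}$ cut out by~$\varepsilon$.
Then $W = \kappa_f(N)$ has $b = (p-1)\rho_f(M)$, and
$\kappa_f(N^{\wedge e}) \cong W^{\otimes e}$.  It remains to allow for the
failure of the product on~$\kappa$ to be commutative.
By~\cite[\S4]{Str99}, the $E$-linear operations on~$\kappa$ form an
exterior algebra over~$\kappa_*$ on Bockstein operations~$Q_i$, and the
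opposite product is the given one composed with
$1 + \sum c_{IJ} \, Q_I \wedge Q_J$, where each term of the sum involves
at least one~$Q_i$.  Filter $W$ by the powers of the ideal generated by
the~$Q_i$.  The action of $\Sigma_e$ preserves the resulting finite
filtration of $W^{\otimes e}$, and is the signed permutation action on
the associated graded.  An idempotent has the same rank on both.
\end{proof}

\subsection{Constancy of ranks}

The next result is a thick subcategory theorem at the point~$c$.  It does
not require regularity.  For rational ring spectra, results of this kind
were obtained by other means by Mathew~\cite{Mat17}.

\begin{proposition} \label{prop:constant}
For each finite CW $R$-module~$M$, the rank $\rho_f(M)$ is independent of
$f \in X$.
\end{proposition}

\begin{proof}
We use induction on the number of cells, which we may assume to be at
least two.  After suspending, the first cell has dimension zero.  Write
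$M$ as the cofibre of the attaching map $\alpha \colon \Sigma^e R \to M'$
of the last cell, where $e \ge -1$, and let $\sigma \colon R \to M'$ be
the inclusion of the first cell.  These define classes
$\alpha_f, \sigma_f \in \kappa_f(M')$.  By induction $M'$, $M'/\sigma$
and $M/\sigma$ have constant rank.  We must show that $\alpha_f$ vanishes
either for all $f \in X$ or for none.

This alternative holds for the image of $\alpha_f$ in
$\kappa_f(M'/\sigma)$, since the cofibre $M/\sigma$ has constant rank.
So we may assume that this image always vanishes, that is,
$\alpha_f = t_f \sigma_f$ with $t_f \in \kappa_e$.  The alternative also
holds for~$\sigma_f$.  We may therefore assume that $\sigma_f \ne 0$ for
all~$f$, and that $e \ge 0$ is even.  The class $\{ f \mid t_f = 0 \}$ is
then the support of $\Phi_r M$, where $r = \rho_f(M') + 1$.  By
Lemma~\ref{lem:connected}(2) it suffices to show that
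$\{ f \mid t_f \ne 0 \}$ is also the support of a small module.

Let $R[z] = R \wedge \Sigma^\infty_+ \mathbb{N}$.  Using Teichm\"uller
lifts in the spherical Witt vectors, each $\lambda \in k$ defines a map
$R[z] \to R$, and each $f \in X$ and $\lambda \in k'$ define a geometric
point $(f,\lambda)$ of $R[z]$.  Recall that $|y_h| = d$, and consider the
map of small $R[z]$-modules
$$
\phi = y_h^e \, \sigma^{\wedge d} - z \, \alpha^{\wedge d} \colon
\Sigma^{ed} A[z] \longto A[z] \wedge_R (M')^{\wedge d} \,.
$$
At $(f,\lambda)$ it induces
$(y_h^e - \lambda t_f^d) \otimes \sigma_f^{\otimes d}$.  Its source and
target have constant rank, since $\rho_f(A) = 2^j$.  Applying a suitable
$\Phi_{r'}$ to its cofibre, we obtain a small $R[z]$-module~$Y$ such that
$$
\rho_{(f,\lambda)}(Y) > 0
\iff
y_h^e - \lambda t_f^d \text{ is not injective on } \kappa_f(A) \,.
$$
The class $y_h$ acts invertibly on $\kappa_f(A)$, because $A/y_h$ is
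$K(h)$-acyclic.  Hence this condition never holds for $\lambda = 0$.
Since $k'$ is algebraically closed, it holds for some $\lambda \in k'$ if
and only if $t_f \ne 0$.

For $\lambda \in k$ let $Y_\lambda$ be the corresponding base change
of~$Y$ to~$R$.  Then $Y_0 = Y/z$ has empty support, so
$Y_0 \wedge_R K \simeq *$ by Lemma~\ref{lem:null}.  Thus $z$ acts
surjectively on the groups $\pi_t(Y \wedge_R K)$.  These are finitely
generated $\Lambda[z]$-modules, periodic in~$t$, so they are all killed
by one polynomial $g \in \Lambda[z]$ with $g(0) = 1$.  If $f \in X$ and
$\rho_{(f,\lambda)}(Y) > 0$, then $Y \wedge_R K$ has positive rank at
$(f,\lambda)$, so $\lambda$ is a root of the reduction $\bar g \in k[z]$.
This polynomial has finitely many roots, all in~$k$.  Hence
$\{ f \mid t_f \ne 0 \}$ is the support of the sum of the $Y_\lambda$
over these roots.
\end{proof}

\subsection{Finite stabilisers}

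Let $E = E_h(k)$, and let $\bG$ be the group of automorphisms of its
formal group over~$k$.  This profinite group acts on~$E$ through
$S_k$-algebra maps.

\begin{lemma} \label{lem:EO}
If $G \subset \bG$ is a finite subgroup, then $\pi_*(E^{hG})$ contains a
periodic sequence of length~$h$.
\end{lemma}

\begin{proof}
For $1 \le i \le h$ the invariant class $\prod_{g \in G} g(v_i)$ is
congruent to $v_i^{|G|}$ modulo $(p,v_1,\dots,v_{i-1})$, so it is a
$v_i$-element of~$E$.  The map $E^{hG} \to E$ is a faithful Galois
extension~\cite[\S6]{MM15}, and therefore the homotopy fixed point
spectral sequence has a horizontal vanishing line at a finite
stage~\cite[Thm.~3.38]{Mat16a}.  It is killed by $|G|$ in positive
filtration, so by the Leibniz rule some power of our class survives to
$x_i \in \pi_*(E^{hG})$.  To be a $v_i$-element means that $E^{hG}/x_i$
is $K(i)$-acyclic and that $E^{hG}[1/x_i]$ is $K(m)$-acyclic for $m>i$.
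By faithfulness this can be tested after base change to~$E$.
\end{proof}

\begin{proposition} \label{prop:stabiliser}
Let $R$ be regular.  After a suitable algebraically closed extension
of~$k$, the ring spectrum $\widehat R$ is $K(h)$-local, and it receives a
map of commutative $S$-algebras from $E^{hG}$ for some finite subgroup
$G \subset \bG$.  In particular, $\pi_*(\widehat R)$ then contains a
periodic sequence of length~$h$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:null} there is a point $f \colon R \to E_h(k')$ in~$X$.
It carries $\fm$ into the maximal ideal, so it extends to an
$S_{k'}$-algebra map on $R_{k'}$.  Extending~$k$, we may assume that
$k' = k$.

The connective cover $\kappa_{\ge0}$ of~$\kappa$ is now an $R$-module of
finite type.  Since $\kappa \wedge V_{h+1} \simeq *$, the module
$\kappa_{\ge0} \wedge V_{h+1}$ is bounded above, hence of finite length.
By Lemma~\ref{lem:small}, $\kappa_{\ge0}$ is a finite CW $R$-module.  The
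cofibre of $\kappa_{\ge0} \to \kappa$ is built by~$k$, so
$$
L_{T(h)} \kappa_{\ge0} \simeq \kappa
\quad\text{and}\quad
\kappa_f(\kappa_{\ge0}) \cong \pi_*(\kappa \wedge_R \kappa) \,.
$$
The last group is thus finite-dimensional over~$\kappa_*$, and it is
nonzero since it maps onto~$\kappa_*$.  By
Proposition~\ref{prop:constant} and Lemma~\ref{lem:connected}(1),
$\kappa_{\ge0}$ builds~$K$.  As $K_0$ is small, the map $K_0 \to K$
factors through a module finitely built by~$\kappa_{\ge0}$.  Applying
$L_{T(h)}$, we find that $\kappa$ finitely builds~$K$.  In particular,
$K(h)$-acyclic modules are $K$-acyclic, and $\widehat R$ is $K(h)$-local.

Consider the cosimplicial commutative $S$-algebras given by
$$
F^s = L_{K(h)} \bigl( E^{\wedge_{S_k} (s+1)} \bigr)
\longto
\Omega^s = L_{K(h)} \bigl( E^{\wedge_R (s+1)} \bigr) \,.
$$
By Lemma~\ref{lem:K} we have
$K_0 \wedge_R \Omega^s \simeq K \wedge_R E^{\wedge_R (s+1)}$.  The
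totalisation of this cosimplicial module is~$K$, because $K$ is finitely
built by the $E$-module~$\kappa$.  Thus
$K_0 \wedge_R \Tot \Omega^\bullet \simeq K$ under~$K_0$.  Inverting $y_h$
shows that $R \to \Tot \Omega^\bullet$ is a $K$-equivalence, and we obtain
a map of commutative $S$-algebras $\Tot \Omega^\bullet \to \widehat R$.

The ring $\pi_*(F^s)$ consists of the continuous functions
$\bG^s \to \pi_*(E)$, as follows from~\cite{DH04} by base change.  Hence
each open and closed subset $U \subset \bG^s$ determines an idempotent
$1_U$ in $\pi_0(F^s)$, and one in $\pi_0(\Omega^s)$.  Each nonzero
idempotent of $\pi_0(\Omega^1)$ cuts out a nonzero summand of
$\kappa \wedge_E \Omega^1 \wedge_E \kappa \simeq \kappa \wedge_R \kappa$,
so there are only finitely many of them.  It follows that there is a
finite nonempty subset $G \subset \bG$ such that $1_U \ne 0$ in
$\pi_0(\Omega^1)$ precisely when $U$ meets~$G$.

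Let $g_1, g_2 \in G$, let $U$ be an open and closed neighbourhood of
$g_1 g_2$, and choose such neighbourhoods $U_i$ of~$g_i$ with
$U_1 U_2 \subset U$.  By the K\"unneth formula, $1_{U_1 \times U_2}$ is
nonzero in $\Omega^2 \simeq L_{K(h)}(\Omega^1 \wedge_E \Omega^1)$.  It is a
multiple of the image of $1_U$ under the middle coface map, so
$1_U \ne 0$ in $\Omega^1$.  Thus $g_1 g_2 \in G$, and $G$ is a subgroup.

The action of~$G$ gives a map from $F^\bullet$ to the cosimplicial algebra
$\prod_{G^\bullet} E$, whose totalisation is $E^{hG}$.  In degree~$s$ the
target is obtained $K(h)$-locally from $F^s$ by inverting the idempotents
$1_{U^s}$, for the open and closed neighbourhoods $U$ of~$G$.  All of
these map to~$1$ in $\pi_0(\Omega^s)$.  Hence
$$
\Omega^\bullet \longto
L_{K(h)} \Bigl( \Omega^\bullet \wedge_{F^\bullet} \prod_{G^\bullet} E \Bigr)
$$
is an equivalence in each degree.  Passing to totalisations, we obtain
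$E^{hG} \to \Tot \Omega^\bullet \to \widehat R$.  The last claim follows
from Lemma~\ref{lem:EO}.
\end{proof}

\section{Local cohomology theorems} \label{sec:theorems}

The residue field~$k$ is again only assumed to be perfect.

\subsection{The Noetherian condition}

\begin{theorem} \label{thm:criterion}
Let $R$ be local, of fp-type at most~$n$.  The following are equivalent.
\begin{enumerate}
\item
The ring $\pi_*(R)$ is Noetherian.
\item
For some finitely generated ideal $J \subset \fn$, the module
$\Gamma_J R$ is built by~$k$.
\item
There is a periodic sequence $x_1, \dots, x_n$ in $\pi_*(R)$ such that
$\pi_*(R)$ is a finitely generated $\Lambda[x_1,\dots,x_n]$-module.
\item
For each $1 \le h \le n$, the ring $\pi_*(L_{T(h)} R)$ contains a
periodic sequence of length~$h$.
\end{enumerate}
In particular, all of these hold if some such $\Gamma_J R$ is a
suspension of~$IR$.
\end{theorem}

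\begin{proof}
Clearly (3) implies (1) and~(4).  It also implies~(2), with
$J = (\fm, x_1, \dots, x_n)$, since $R/J$ has finite length and builds
$\Gamma_J R$.

Condition (3) is $(F_0)$.  By Lemma~\ref{lem:step}, to prove it we need
only assume $(F_j)$, for some $j \ge 1$, and show that $(B_r)$ is
eventually constant.  Under~(1) this is a chain of submodules of a
Noetherian module.  Under~(4) we may extend $k$ to its algebraic closure,
by faithful flatness.  At a point of height~$h$, Lemma~\ref{lem:K} makes
$\widehat R$ an algebra over $L_{T(h)} R$, so
Proposition~\ref{prop:locus} shows that $Z$ is empty and that the chain
is eventually constant.

Finally assume~(2).  Squaring the generators of~$J$, we may take them to
have even degree.  The small module $N = (R \wedge V_{n+1})/\fm$ has
finite length, and it builds~$k$ because $k \wedge_R N$ is nontrivial.
Hence $N$ builds the small module $R/J \simeq R/J \wedge_R \Gamma_J R$,
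and so finitely builds it.  Thus $R/J$ has finite length.  Applying
Nakayama's lemma to one generator at a time, we find that $\pi_*(R)$ is
finite over the polynomial $\Lambda$-algebra on the generators of
positive degree.  This gives~(1).
\end{proof}

\subsection{Local cohomology theorems by regularity}

\begin{theorem} \label{thm:main}
Let $R$ be regular, of fp-type at most~$n$, and let $a$ be the top degree
of $\pi_*(k \wedge_R k)$.  Then there is a periodic sequence
$x_1, \dots, x_n$ in $\pi_*(R)$ such that $\pi_*(R)$ is a finitely
generated $\Lambda[x_1,\dots,x_n]$-module.  Moreover, there are
equivalences of $R$-modules
\begin{gather*}
\Gamma_{(\fm,x_1,\dots,x_n)} R = \Gamma_{\fn} R
  \simeq \Cell_k R \simeq \Sigma^{-a} IR \,, \\
\Gamma_{(p,x_1,\dots,x_n)} R \simeq C^f_n R \simeq C_n R \,,
\end{gather*}
and the natural map $L^f_n R \to L_n R$ is an equivalence.
\end{theorem}

\begin{proof}
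For the first claim we again assume $(F_j)$ with $j \ge 1$, take $k$ to
be algebraically closed, and must show that $Z$ is empty.  If not, choose
$c \in Z$ of maximal height.  By Proposition~\ref{prop:locus}(1), it
remains a point of maximal height after any further algebraically closed
extension of~$k$.  Then Proposition~\ref{prop:stabiliser} contradicts
Proposition~\ref{prop:locus}(2).

Write $x$ for the sequence $x_1, \dots, x_n$.  The ideal $(\fm,x)$ has
radical~$\fn$.  The module $R/(\fm,x)$ has finite length and
$k \wedge_R R/(\fm,x)$ is nontrivial, so $R/(\fm,x)$ and $k$ build one
another.  With Proposition~\ref{prop:gorenstein} this gives the first
line.  The small modules $R \wedge V_{n+1}$ and $R/(p,x)$ have bounded,
$p$-power torsion homotopy.  So $p$ and the $x_i$ act nilpotently on the
former, and each $w_m$ acts nilpotently on $R/(p,x) \wedge V_m$.  Hence
these two modules build one another, and
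$\Gamma_{(p,x)} R \simeq C^f_n R$.

Let $W$ be the fibre of $L^f_n S \to L_n S$, and put $N = W \wedge R$.
Both localisations are smashing~\cite{Rav92}, so it remains to prove that
$N \simeq *$.  We have $W \wedge W \simeq W$, and $W$ annihilates
$E(n)$-local spectra and Eilenberg--MacLane spectra.  We may take $k$ to
be algebraically closed, and use Section~\ref{sec:closed} with $j=0$.
Suppose that $\pi_*(N)[1/x_i] \ne 0$ for some~$i$.  Then the localisation
of $\pi_*(N)$ at some closed point~$c$ is nonzero, and it remains so
after extending~$k$.  By Lemma~\ref{lem:completion} and the faithful
flatness of completion,
$$
\pi_*(W \wedge \widehat R) \cong \widehat P \otimes_P \pi_*(N) \ne 0 \,.
$$
This is impossible, since by Proposition~\ref{prop:stabiliser} we can
arrange that $\widehat R$ is $K(h)$-local, with $h \le n$.  Therefore
$N \simeq \Gamma_{(x)} N$ is built by the bounded module $R/(x)$, which
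$W$ annihilates.  Hence $N \simeq W \wedge N \simeq *$.
\end{proof}

For $\Lambda = \bZ_p$ we write $I_{\bZ_p} R$ for the Anderson dual
of~$R$, as in~\cite[\S3]{BGR21}.

\begin{corollary} \label{cor:anderson}
If moreover $\pi_0(R) = \bZ_p$, then there are equivalences of
$R$-modules
\begin{gather*}
\Gamma_{(p,x_1,\dots,x_n)} R \simeq C^f_n R \simeq C_n R
  \simeq \Sigma^{-a} IR \,, \\
\Gamma_{(x_1,\dots,x_n)} R \simeq \Sigma^{1-a} I_{\bZ_p} R \,.
\end{gather*}
\end{corollary}

\begin{proof}
The first line is the case $\fm = (p)$ of the theorem.  Since
$\Gamma_p I_{\bZ_p} R \simeq \Sigma^{-1} IR$, it shows that the two sides
of the second line agree after applying~$\Gamma_p$, and hence after
$p$-completion.  The local cohomology at $(x)$ of a finitely generated
graded $\bZ_p[x]$-module is finitely generated over~$\bZ_p$ in each
degree.  So both sides have finitely generated homotopy groups
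over~$\bZ_p$, and are already $p$-complete.
\end{proof}

\subsection{Examples}

The hypotheses can often be checked in mod~$p$ cohomology.  Let $\cA$
denote the Steenrod algebra.

\begin{corollary} \label{cor:cyclic}
Let $R$ be a connective, $p$-complete commutative $S$-algebra with
$H^*(R) \cong \cA/\!/\cB$, where $\cB$ is a finite sub Hopf algebra
of~$\cA$.  Then Theorem~\ref{thm:main} applies to~$R$, with $a$ equal to
the top degree of~$\cB$.
\end{corollary}

\begin{proof}
The homotopy groups of~$R$ are finitely generated over~$\bZ_p$, and
$\pi_0(R)$ is a quotient of~$\bZ_p$, so $R$ is local.  Its cohomology is
finitely presented over~$\cA$, so it has finite fp-type
by~\cite[Prop.~3.2]{MR99}.  By~\cite[Thm.~4.7]{MM65} we have
$\cA_* \cong H_*(R) \otimes \cB_*$ as $H_*(R)$-modules.  Hence
$\pi_*(\bF_p \wedge_R \bF_p) \cong \cA_* \otimes_{H_*(R)} \bF_p
\cong \cB_*$.
\end{proof}

\begin{example}
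At $p=2$ the corollary applies to $ko$, with $\cB = \cA(1)$ and $a=6$,
and to $\tmf$, with $\cB = \cA(2)$ and $a=23$, by~\cite{Mat16b}.  In the
second case $x_1$ and $x_2$ play the roles of $B$ and~$M$
in~\eqref{eq:tmf}.  These spectra are also regular at the odd
primes~\cite[Cor.~5.14]{BGR21}.  The connective covers of Lubin--Tate
spectra are regular ring spectra of arbitrarily large finite fp-type.
\end{example}

\begin{example}
For $p$ odd, the connective cover of $L_{K(1)} S$ is local of
fp-type~$1$.  Its homotopy is unbounded, and all classes of positive
degree are nilpotent, so it is not Noetherian.  By
Theorem~\ref{thm:criterion}, this image-of-$J$ spectrum has no local
cohomology theorem with respect to any finitely generated ideal.
\end{example}

\begin{remark} \label{rem:open}
One may ask whether every regular~$R$ has Noetherian homotopy, with no
bound on the fp-type.  This includes $\bF_p$-algebras with unbounded
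homotopy, for which it would be a connective analogue of the theorem
of~\cite{DW94}.  Our argument does not decide that case, since it relies
on Lubin--Tate theory to supply parameters at each closed point.
\end{remark}

\end{document}
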